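# Limits of extended formulations for binary polynomial optimization: treewidth and β-hypertree width

Claude

*Autonomous unpublished manuscript*

**Abstract.** Del Pia and Khajavirad gave polynomial-size extended formulations of the pseudo-Boolean polytope for logarithmic treewidth and for β-acyclic hypergraphs, and asked where the boundary lies. We limit how far either condition can be relaxed. For every graph of treewidth k, each linear or semidefinite formulation has size 2^{k/polylog k}. This proves a conjecture of Aboulker et al. up to the polylogarithmic factor; the previous exponent was about k^{1/9}. Along the way we obtain explicit 0/1 polytopes whose semidefinite extension complexity is exponential in their dimension. We also show that bounded β-hypertree width does not guarantee even quasi-polynomial formulations.

## 1. Introduction

The *multilinear polytope* of a hypergraph (V,E) is the convex hull of the vectors ((x_v)_{v∈V}, (∏_{v∈e} x_v)_{e∈E}) with x∈{0,1}^V. The *pseudo-Boolean polytope* [DK] also allows signed edges, in which some factors x_v are replaced by 1−x_v. For a graph G, the multilinear polytope is the correlation polytope COR(G).

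Let xc(P) be the least number of inequalities in a linear extended formulation of P. Let sxc(P) ≤ xc(P) be the least matrix size in a semidefinite one. Neither increases on passing to a face or an affine image.

### Previous results

**Explicit lower bounds.** Counting arguments give 0/1 polytopes in dimension n with xc and sxc equal to 2^{Ω(n)} (Rothvoß; Briët, Dadush and Pokutta). The best explicit bound was xc ≥ 2^{Ω(n/log n)} [GJW]. Lee, Raghavendra and Steurer [LRS] proved the first superpolynomial bounds on sxc for explicit polytopes. Recently, [OAI] proved sxc ≥ 2^{Ω(n)} for the matching polytope of K_n, whose dimension is Θ(n²). Kothari and Lin [KL] proved that semidefinite relaxations beating a random assignment for Max-3XOR have size 2^{Ω(n/log² n)}.

**Treewidth.** Treewidth k gives formulations of size 2^{k+1}|V| (Wainwright and Jordan; see [DK]). Aboulker, Fiorini, Huynh, Macchia and Seif [A+] conjectured that xc(COR(G)) ≥ 2^{Ω(k)} for every graph of treewidth k. They proved this in proper minor-closed classes. For general graphs, their argument and the grid theorem [CT] give 2^{k^{1/9−o(1)}}. The grid argument was transferred to pseudo-Boolean polytopes in [DK2].

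**Unbounded rank.** The *β-hypertree width* of a hypergraph is the largest hypertree width of a subset of its edges. Width 1 means β-acyclic. Tractability has been extended from β-acyclicity to bounded point-width, given a decomposition [CRŽ], and to bounded nest-set width [DK2]. Bounded β-hypertree width was left open in [CRŽ]. The known hardness result treats the width as a parameter [OPS].

### New results

**Theorem A.** There are explicit n-vertex graphs F_n of bounded degree with sxc(COR(F_n)) ≥ 2^{Ω(n)}. Moreover, for fixed 0<ε<1/4, every semidefinite relaxation of n-variable Max-3XOR that has value at most 1−ε on all instances of optimum at most 1/2+ε has size 2^{Ω(n)}.

Both bounds are optimal up to the constant in the exponent. Relaxations are meant in the sense of [LRS].

**Theorem B.** There is a constant C such that the following holds for every graph G of sufficiently large treewidth k. For every graph F with at most k/log^C k vertices and edges, COR(F) is a projection of a face of COR(G). Consequently,

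$$\mathrm{xc}(\mathrm{COR}(G))\ \ge\ \mathrm{sxc}(\mathrm{COR}(G))\ \ge\ 2^{\Omega(k/\log^C k)}.$$

To apply this to a hypergraph, let G be its intersection graph, which joins two vertices if they share an edge. Take all signings of all edges. Then x_u x_v is a sum of signed-edge coordinates, so COR(G) is a linear image of this pseudo-Boolean polytope.

Thus, for hypergraphs with n vertices and edges and rank O(log n), all signings have polynomial-size formulations **if** k=O(log n), and **only if** k ≤ log n·(log log n)^{O(1)}. The previous necessary condition was k ≤ (log n)^{9+o(1)}.

**Theorem C.** There are hypergraphs of arbitrarily large size n and β-hypertree width at most 115 whose multilinear polytopes satisfy

$$\mathrm{xc}\ \ge\ \mathrm{sxc}\ \ge\ 2^{2^{\Omega(\sqrt{\log n})}}.$$

Unless NP has quasi-polynomial-time algorithms, none of binary polynomial optimization, weighted MaxSAT, Max-CSP and #SAT can be solved in quasi-polynomial time on instances of β-hypertree width at most 115.

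I do not remove the polylogarithmic factor in Theorem B, and Theorem C does not cover the decision problem SAT. A full characterization for unbounded rank also remains open.

Logarithms have base 2. The set of edges leaving a vertex set U is δ(U).

## 2. Proof of Theorem A

We use the pattern matrices and pseudo-expectations of [LRS]. As in [KL], we seek a factorization with little high-degree Fourier weight. I have not compared the following lemma with the methods of [OAI].

Norms are Frobenius norms. For x∈({±1}^b)^n and s∈[b]^n, put x_s=(x_{1,s_1},…,x_{n,s_n}). Expectations over x and s are uniform, and χ_I(z)=∏_{i∈I}z_i.

**Lemma 1.** Let L≥1 and b≥2L⁴. Let A(x) be positive semidefinite (psd) r×r matrices, and put A_s(z)=E[A(x) | x_s=z]. There are psd matrices K_s, with r×r blocks indexed by I,J⊆[n], such that

$$A_s(z)=\sum_{I,J}L^{-|I|-|J|}\chi_I(z)\chi_J(z)\,K_s[I,J],\qquad \mathbb E_s\|K_s\|^2\le \mathbb E_x\|A(x)\|^2 .$$

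*Proof.* First let n=1. Write A_s(±1)=Ā±Δ_s, where Ā=E A(x) and Δ_s=E[x_sA(x)]. Define symmetric matrices U,V by U±V=A_s(±1)^{1/2}. Then

Ā=U²+V², Δ_s=UV+VU, −U⪯V⪯U.

Let K_s=[U, LV]^T[U, LV]. The required identity holds because A_s(z)=(U+zV)².

Since U is psd, tr(UVUV)≥0. Hence

‖Δ_s‖² = 2tr(U²V²)+2tr(UVUV) ≥ 2tr(U²V²).

In an eigenbasis of V we have (U²)_{jj} ≥ U_{jj}² ≥ V_{jj}². Therefore tr V⁴ ≤ tr(U²V²). It follows that

$$\|K_s\|^2=\|U^2+L^2V^2\|^2\le\|\bar A\|^2+2L^2\operatorname{tr}(U^2V^2)+L^4\operatorname{tr}V^4\le\|\bar A\|^2+2L^4\|\Delta_s\|^2 .$$

Averaging over s∈[b] gives at most ‖Ā‖²+Σ_s‖Δ_s‖². By Parseval this is at most E‖A(x)‖².

For general n, apply this case to x_1, separately for each value of (x_2,…,x_n). For each s_1 we obtain a psd 2r×2r function of (x_2,…,x_n). Apply the induction hypothesis to that function. The identities are linear, so they compose, and so do the norm bounds. ∎

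A *pseudo-expectation of degree 2d* is a linear functional Ẽ on functions of degree at most 2d on {±1}^n, with Ẽ1=1 and Ẽp²≥0 whenever deg p≤d.

**Proposition 2.** Let f:{±1}^n→[0,1] have degree at most 2d, and suppose Ẽf≤−ε<0 for a pseudo-expectation of degree 2d. If b≥2 and f(x_s)=tr(A(x)B_s) for psd r×r matrices A(x) and B_s, then

r ≥ ε·2^{−n}(b/2)^{d/4}.

*Proof.* Restrict to the sum of the ranges of the A(x). After a congruence, we may assume that the identity maximizes the determinant over the convex hull of the A(x). First-order optimality gives tr A(x)≤r. Since the identity is in that hull, tr B_s≤1. Thus ‖A(x)‖≤r and ‖B_s‖≤1.

Apply Lemma 1 with L=(b/2)^{1/4}, and fix s with ‖K_s‖≤r. The matrix with entries M_{IJ}=tr(B_sK_s[I,J]) is psd and has norm at most r. Also

$$f(z)=\operatorname{tr}(A_s(z)B_s)=\sum_{I,J}L^{-|I|-|J|}M_{IJ}\,\chi_I(z)\chi_J(z).$$

Cauchy–Schwarz gives |Ẽχ_I|≤1 for |I|≤2d. Extend Ẽ by zero on the other characters.

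The terms with |I|,|J|≤d form a sum of squares of degree-d polynomials, so they contribute at least 0 to Ẽf. The other terms contribute at least −L^{−d}Σ|M_{IJ}| ≥ −L^{−d}2^n r. Hence ε≤L^{−d}2^n r. ∎

If d=Ω(n) and ε≥1/poly(n), a sufficiently large **constant** b gives r≥2^{Ω(n)}.

**The graphs.** Take the unsatisfiable Tseitin system of an explicit cubic expander. It has n variables and h=2n/3 parity equations, each on three variables. Grigoriev [G] gives a pseudo-expectation of degree Ω(n) that satisfies all the equations. Put

f = (number of violated equations − 1)/h.

Then 0≤f≤1 and Ẽf=−1/h.

Create a vertex for each 0/1 variable (1−x_{i,j})/2. For each equation, and each choice u,v,w of one copy of each of its variables, add a vertex y and make {u,v,w,y} a clique. This graph F has bounded degree and O(n) vertices.

On binary points, uv−2uy−2vy+3y is nonnegative and vanishes exactly when y=uv. So the equations y=uv define a face of COR(F). On this face every monomial in u,v,w is a coordinate. Each f(x_s) is therefore a nonnegative affine function on the face.

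By the factorization theorem [GPT], a semidefinite formulation of size r gives a factorization as in Proposition 2. Thus r≥2^{Ω(n)}. Adding isolated vertices gives graphs of every order.

**Max-3XOR.** By [G, S], there are instances with optimum at most 1/2+ε and value 1 under a pseudo-expectation of degree Ω(n). Let f=1−ε−val, where val is the fraction of satisfied equations. For each s, the function val(x_s) is an instance on bn variables with the same optimum. A relaxation as in the theorem gives a psd factorization of f(x_s) of its own size [LRS, Proposition 6.1]. Proposition 2 completes the proof. ∎

## 3. Minors in locally expanding graphs

The proof of Theorem B has two parts. Here we show that a graph which expands on small scales contains all graphs of size nearly its treewidth as minors. Section 4 shows that quadratic gadgets can supply this expansion in any graph.

We use the following known results.

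- **(R1)** [R] A graph of treewidth k has a set W of at least k/4 *terminals* such that |δ(U)|≥min(|W∩U|,|W∖U|) for all U.
- **(R2)** [KS] A connected n-vertex multigraph with minimum cut m₀ has O(n^{2j}) cuts of size at most jm₀, for integers j≥1.
- **(R3)** [KRV] On an even number n of vertices, one can adaptively choose O(log² n) bisections so that, whatever perfect matchings across them are returned, their union has edge expansion Ω(1).
- **(R4)** [CN] An n-vertex graph with maximum degree Δ and edge expansion at least α∈(0,1) contains as a minor every graph with at most (α/Δ)^{c₀}n/(c₀ log n) vertices and edges. Here c₀ is absolute.

For a sum X of independent [0,1]-valued variables, we use the Chernoff bounds Pr[X≥t]≤2^{−t} for t≥6EX, and Pr[X≤EX/2]≤e^{−EX/8}.

**Proposition 3.** There is a constant c with the following property. Let D≥c be an integer and T=D^c. Let Γ be a multigraph of maximum degree at most D, with between 2T and 2^D vertices, such that

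$$|\delta(U)|\ge D^{-1}\min(|U|,\ |V(\Gamma)\setminus U|,\ T)\quad\text{for all }U.\tag{1}$$

Then every graph with at most tw(Γ)/D^c vertices and edges is a minor of Γ.

The use of edge sampling with (R3) follows Rao and Zhou. Routing by random walks and the local lemma goes back to Broder, Frieze and Upfal.

*Proof.* Take c to be a large integer. We may assume tw(Γ)≥D^c.

**Step 1: cores.** Call C a *core* if |C|≥T and each partition (A,B) of C has at least min(|A|,|B|)/(4D²) crossing edges. Take a maximal family of disjoint cores, and let R be the set of remaining vertices.

Given U⊆R, split it repeatedly along partitions that violate the expansion condition. Charge each cut to its smaller side. At most |U|·log|U|/(4D²) ≤ |U|/(4D) edges are cut. By maximality, all final pieces have fewer than T vertices. Summing (1) over the pieces gives

|δ(U)| ≥ |U|/(2D) for all U⊆R.

In particular, there is a core.

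Consider the lazy random walk that takes each incident edge with probability 1/(2D). Its transition matrix is symmetric. By Cheeger's inequality, this walk on any Γ[C] has spectral gap Ω(D^{−6}). By the Dirichlet form of that inequality, the walk killed on leaving R has spectral radius 1−Ω(D^{−4}).

Put ℓ=D⁸. An ℓ-step walk in Γ meets a core with probability 1−2^{−Ω(D²)}. An ℓ-step walk in Γ[C] ends at any prescribed vertex of C with probability at least 1/(2|C|).

Start an independent ℓ-step walk at every vertex of Γ. In expectation, at most ℓ+1 of them visit a given vertex. By Chernoff, we can therefore fix walks R_v, from each v to its first core vertex, such that each has length at most ℓ and each vertex lies on at most 7ℓ of them. Partition V(Γ) into *classes* according to the core reached. Each class contains its core.

Define a random connected set Q_v as follows. Choose a uniform *target* in the core of v. Extend R_v by an ℓ-step walk in that core, conditioned to end at the target, and let Q_v be the set of visited vertices. Each extension is at most twice as likely as under the unconditioned walk. Hence

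$$v\in Q_v,\qquad |Q_v|\le3\ell,\qquad \sum_v\Pr[z\in Q_v]\le 7\ell+14\ell(\ell+1)\le16\ell^2\quad\text{for all }z.\tag{2}$$

**Step 2: sampling.** Take W from (R1). A *link* is an edge between different classes. An *object* is a link or a terminal, and we also regard it as a set of two vertices or one vertex. Define

$$\omega_o(z)=\sum_{v\in o}\Pr[z\in Q_v],\qquad \kappa(o,o')=\sum_z\omega_o(z)\,\omega_{o'}(z).$$

By (2), Σ_{o′}κ(o,o′) ≤ 6ℓ·16(D+1)ℓ² ≤ D^{26}. Say that distinct objects *conflict* if κ(o,o′)≥D^{−6}. Each object has at most D^{32} conflicts.

Put ρ=D^{−101}. Independently, sample each link with probability D^{−33} and each terminal with probability ρ/6. Give each link one of D³ colors at random. *Keep* a sampled object if no conflicting object is sampled. A sampled object is kept with probability at least 1/2.

We claim that, with probability at least 1−2^{−D}, both of the following hold.

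**(a)** For each kept o, the sum of κ(o,o′) over kept o′≠o is at most D^{−4}.

**(b)** For each union U of classes and each color, the number of kept links of that color in δ(U) is at least the number of kept terminals on one of the two sides.

For (a), sum κ(o,o′) over the sampled objects o′≠o that do not conflict with o. The terms are at most D^{−6}, and the mean is at most D^{−7}. The sum exceeds D^{−4} with probability at most 2^{−D²}. There are at most (D+1)2^D objects.

For (b), let U be nonempty and proper, and put m=|δ(U)|. Both sides contain a core, so m≥T/D by (1). Greedily choose at least m/(2D^{64}) links in δ(U) whose closed conflict neighborhoods are disjoint. These links are kept with a given color independently, each with probability at least D^{−36}/2. So at least ρm of them are, except with probability e^{−ρm/4}.

One side of the cut has at most m terminals. At most ρm of these are sampled, except with probability 2^{−ρm}.

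Now contract the classes. The resulting multigraph has minimum cut m₀≥T/D, so ρm₀≥D² when c≥104. By (R2), the probability that (b) fails is at most

$$(D^3+1)\sum_{j\ge1}O\big(2^{2(j+1)D}\big)\,e^{-jD^2/4}=2^{-\Omega(D^2)}.$$

This proves the claim.

The expected number of kept terminals is at least ρ|W|/12. We can thus fix an outcome satisfying (a) and (b), and an even set W′ of at least ρ|W|/30 kept terminals.

**Step 3: an expander on W′.** Play D³ rounds of (R3) on W′, using arbitrary bisections once the strategy ends. In round i, use the kept links of color i. By (b) and the max-flow min-cut theorem, the two halves of the bisection can be matched by edge-disjoint paths in the contracted multigraph. Return this matching. The union X of the matchings has degree D³ and edge expansion Ω(1).

Each matching edge corresponds to a sequence of objects: a terminal, some links (possibly none), and another terminal. Two consecutive objects o,o′ contain vertices v∈o and v′∈o′ in a common class. Call this occurrence a *junction*. Each object in use lies in between 2 and D³ junctions.

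**Step 4: disjoint branch sets.** Independently for each junction, choose one uniform target and sample Q_v and Q_{v′} with that target. Call o∪Q_v and o′∪Q_{v′} the two *halves* of the junction, owned by o and o′ respectively. They are connected, and they intersect.

A *bad event* is that two given halves, with different owners and from different junctions, intersect. A half owned by o contains z with probability at most ω_o(z). So if the owners are o and o″, the event has probability at most κ(o,o″).

By (a), the bad events involving a given junction have total probability at most 2D³·D^{−4}=2/D. Each bad event depends on two junctions. The asymmetric Lovász local lemma, with weights twice the probabilities, gives an outcome with no bad event.

Each object lies in its own halves at two or more junctions. It is therefore disjoint from every half with another owner. At a junction with halves H and H′, owned by o and o′, take a shortest path in H from o to H′. Assign this path, without its last vertex, to o. Assign H′ to o′.

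The objects, together with the sets assigned to them, form disjoint connected sets. They are adjacent at every junction. So the simple graph underlying X is a minor of Γ. It has at least tw(Γ)/D^{102} vertices, degree at most D³, and edge expansion Ω(D^{−3}). Apply (R4), and take c large enough. ∎

## 4. Proof of Theorem B

A *separation* (A,B) consists of two vertex sets that cover the graph, with every edge inside one of them. Its order is |A∩B|. A choice of a *light* side for every separation of order less than θ, such that no three light sides cover the vertices, defines a tangle of order θ.

We need two more known results.

- **(R5)** [CC] A graph of treewidth k has a minor with maximum degree 3, with k^{O(1)} vertices and treewidth at least k/log^{O(1)}k.
- **(R6)** For each g there is θ=g^{O(1)} with the following property. Suppose a graph has a tangle of order θ and a vertex set Z with 1≤|Z|≤g. Suppose no separation of order less than |Z| has Z in its light side. Then there is a g×g grid minor in which the first |Z| branch sets of a boundary row each contain a vertex of Z.

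Statement (R6) is [MSW, 1.2]. Their proof takes θ from the unrooted tangle version for a grid of side O(g²). That version has a polynomial bound [KTW, §14; TW, Theorem 4.2].

### 4.1 Grids can replace cliques

Suppose V(F)⊆V(G). Say that G *realizes* F if some coordinate projection, keeping x_v for each v∈V(F), maps a face of COR(G) onto COR(F). This relation is transitive.

The common zeros of nonnegative quadratic polynomials supported on G form the vertex set of a face. The polynomial (x_u−x_v)² contracts an edge. So G realizes each of its minors, with any chosen representatives of the branch sets.

The next lemma is a rooted form of the grid construction in [A+]. It uses McColl's XOR crossover.

**Lemma 4.** A grid of side O(t²) realizes the complete graph on the first t vertices of a boundary row.

*Proof.* Consider a triangle uvw with an inner vertex y. The polynomial (u+v+w−2y)² vanishes for some y exactly when w=u⊕v.

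Glue three such triangles uvw, vwu′ and uwv′. They enforce u′=u and v′=v. The resulting graph is planar, with u,v,u′,v′ in this order on its outer face. It is a minor of a constant-size grid with these four vertices at the corners. Thus it swaps two adjacent wires, and its edge uv records their product.

Copy the t variables along parallel wires. Reverse their order by t(t−1)/2 adjacent swaps. Every pair meets in some gadget. ∎

### 4.2 Clusters

By (R5), we may assume that G is connected and has maximum degree 3. We may also assume that it has N=k^{O(1)} vertices, where k is its treewidth. Put λ=⌈log N⌉=Θ(log k), and take W from (R1).

Let g=O(λ²) be the grid size in Lemma 4 for t=126λ, and take θ from (R6). Fix a constant integer a≥4 such that

σ := λ^a ≥ 280λ(θ+126λ).

Put D=λσ and T=D^c, with c from Proposition 3. All these quantities are polylogarithmic in k.

For nonempty S⊆V(G), define ∂S=|δ(S)|+|S∩W|≥1. Among partitions of V(G) into sets with ∂S≤T, choose one minimizing

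Σ_S φ(∂S), where φ(d)=d(λ+log d).

Potentials of this kind are due to Chuzhoy. Note that λd≤φ(d)≤2λd for 1≤d≤T.

Call the parts *clusters*. Let w(v) be the number of edges at v that leave its cluster, plus 1 if v∈W. Then w(v)≤4, and w(S)=∂S for each cluster S.

**Lemma 5.**

1. Each partition (A,B) of a cluster has at least min(w(A),w(B))/(8λ) crossing edges. Clusters are connected.
2. Each union U of clusters has |δ(U)| ≥ ¼·min(w(U), w(V∖U), T).

*Proof.* (1) Let p=w(A)≤q=w(B) and d=p+q. Suppose that e<p/(8λ) edges cross. Then q+e≤d and p+e≤9d/16, so splitting the cluster is allowed. It changes the potential by

$$\varphi(p+e)+\varphi(q+e)-\varphi(d)\le 2e(\lambda+\log d)-(p+e)\log\frac d{p+e}\le4\lambda e-\frac p2<0,$$

a contradiction. A partition into nonempty sets with e=0 would have p=∂A≥1. Hence clusters are connected.

(2) We may assume that U is nonempty and contains at most half of W. Then ∂U≤2|δ(U)|. If ∂U>T, we are done. Otherwise, merging U into one cluster is allowed. Minimality gives λw(U)≤φ(∂U)≤4λ|δ(U)|. ∎

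Call a cluster S *large* if w(S)≥σ. Partition each large cluster into connected *groups* of weight between λ³ and 4λ³. To do this, root a spanning tree at a leaf and repeatedly remove a minimal rooted subtree of weight at least λ³. Merge any remainder into an adjacent group. Each cluster that is not large forms a single group.

**Lemma 6.** Let S be a large cluster, and let M⊆S with 1≤|M|≤126λ. Then G[S] has a separation (A,B) such that M⊆A, no group is contained in A, and G[B] realizes the complete graph on Z=A∩B.

*Proof.* For any separation (A,B) of G[S] of order j, at most 3j edges join A to B∖A. By Lemma 5(1),

$$\min(w(A),w(B))\le24\lambda j+4j\le28\lambda j.\tag{3}$$

Choose (A,B) of minimum order subject to M⊆A and w(A)≤w(S)/3. The pair (M,S) is a candidate, so |Z|≤126λ. By (3), w(A)=O(λ²).

Hence A contains no group, and w(A)≤w(S)/10. Since S is connected, Z is nonempty.

Let (P,Q) be a separation of G[B] of order j<θ. Then (A∪P,Q) is a separation of G[S] of order at most j+|Z|. By (3) and the choice of σ, one of P,Q has weight at most w(S)/10. Call that side light. Since w(B)≥9w(S)/10, this defines a tangle of order θ in G[B].

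Suppose P is light, Z⊆P and j<|Z|. Then (A∪P,Q) has order j and w(A∪P)≤w(S)/5. This contradicts the choice of (A,B). So (R6) applies to G[B] and Z, and Lemma 4 finishes the proof. ∎

### 4.3 An auxiliary expanding graph

Define a multigraph Γ whose vertices are the groups. Its *real* edges are the edges of G between different clusters. On the groups of each large cluster, add an expander of bounded degree and constant edge expansion. Every group has weight between 1 and σ, so Γ has maximum degree at most D.

**Γ satisfies (1).** Let U be a set of groups, and put m=|δ_Γ(U)|. Move each cluster entirely to the side containing most of its groups. The added expanders ensure that only μ=O(m) groups move. The resulting cut has at most m+σμ real edges. By Lemma 5(2),

min(|U|, |V(Γ)∖U|, T) ≤ μ+4(m+σμ) ≤ Dm.

**Γ has large treewidth.** Some tw(Γ)+1 or fewer groups separate Γ into components that each contain at most half of W. In G, delete the edges leaving the clusters of those groups. At most T(tw(Γ)+1) edges are deleted.

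Every other cluster is connected in Γ, and a single cluster has at most T≤|W|/2 terminals. Thus each remaining component of G contains at most half of W. Some union of components contains between a quarter and three quarters of W. By (R1), T(tw(Γ)+1)≥|W|/4.

So tw(Γ)≥k/(20T). In particular, Γ has at least 2T vertices. It has at most N≤2^D vertices, so Proposition 3 applies.

### 4.4 Embedding F

Every graph is a minor of a subcubic graph of linear size, so assume F is subcubic. Replace each vertex of F by T copies and each edge by K_{T,T}. For C large enough, Proposition 3 gives a minor model of this blow-up in Γ.

Independently choose one copy of each vertex of F at random. This gives a model of F. A cluster has at most T groups, so it meets at most one chosen branch set in expectation. By Chernoff and a union bound, we can choose the copies so that every cluster meets at most 6λ branch sets.

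Now make the groups of each cluster into a clique. Fix one connecting edge for each edge of F. In each branch set, choose a vertex and shortest paths, within the branch set, to the ends of its at most three connecting edges. Let Γ′ consist of these vertices, paths and connecting edges. It still has F as a minor.

A shortest path has at most two vertices in a clique. So each branch set contributes at most 6 groups and 15 incident edges to any cluster.

For a large cluster S met by Γ′, let M consist of the ends in S of the real edges of Γ′, and one vertex from each group of S used by Γ′. Then |M|≤21·6λ=126λ. Apply Lemma 6, delete B∖A, and make Z a clique. Doing this in all such clusters gives a graph G⁺. The clusters are disjoint, so G realizes G⁺.

Finally, Γ′ is a minor of G⁺. Represent a used group K of a large cluster by K∩A, and any other used group by itself. Since K is connected and not contained in A, every component of G[K∩A] meets Z. The clique on Z therefore makes these sets connected and pairwise adjacent within their cluster. The real edges of Γ′ survive because M⊆A.

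Hence G realizes F. Taking F from Theorem A gives the lower bound. ∎

## 5. Proof of Theorem C

We build a *channel* that copies m bits. Yet, in every subset of its edges, a set covered by two remaining edges separates the inputs from the outputs.

### 5.1 Construction

Let m be a power of two. The channel C_1 has an input u, an output o, and the rule u=o.

For m≥2, take *stages* D_0,…,D_m. Each consists of two disjoint copies of C_{m/2}, and so has m inputs and m outputs. The inputs of C_m are those of D_0. Its outputs are new variables o_1,…,o_m.

Between D_{i−1} and D_i we place *tap i*. Within this tap, write x_1,…,x_m for the outputs of D_{i−1}, and y_1,…,y_m for the inputs of D_i. For a∈{0,1}, introduce *blocks* of new variables P^a={p^a_1,…,p^a_m} and Q^a={q^a_1,…,q^a_m}. For all a and j, impose these rules:

- **(I)** p^a_j=1 if and only if x_i=x_j=a.
- **(II_a)** If P^{1−a} is all zero, then q^a_j=p^a_j.
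- **(III_a)** If P^{1−a} is all zero, then q^a_j=1 if and only if y_j=a.
- **(IV_a)** If Q^a is all zero, then o_i=1−a.

Let π be the sum of all differences q^a_j−p^a_j, over all taps at all levels of the recursion.

**Lemma 7.** Every solution of the rules has π≥0. Each input extends to exactly one solution with π=0, and in this solution the outputs equal the inputs.

*Proof.* In tap i, let a=x_i. Rule (I) makes P^{1−a} zero and gives p^a_i=1. Rules (II_a) and (III_a) then say that Q^a=P^a and y=x. Rules (II_{1−a}), (III_{1−a}) and (IV_a) are vacuous.

The tap contributes Σ_j q^{1−a}_j≥0 to π. If this contribution is zero, (IV_{1−a}) says that o_i=x_i. The lemma follows by induction. ∎

The *guard* of a rule is the block in its premise, or the empty set if there is none. Each rule has at most three further variables. The edges of the hypergraph H_m are the nonempty sets formed by the guard of a rule and any subset of its further variables. The size satisfies n(m)≤2(m+1)n(m/2)+O(m³), so n=m^{O(log m)}.

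Complement all p- and q-variables. The indicator that a rule is violated becomes the monomial of its guard times a polynomial in its further variables. It is thus a nonnegative affine function on the multilinear polytope of H_m.

Setting these functions to zero, and then setting π=0, defines a face. On this face, the original variable p^1_j in top-level tap i equals u_iu_j, where u is the input. So the face maps affinely onto COR(K_m). Theorem A gives

$$\mathrm{sxc}\ \ge\ 2^{\Omega(m)}\ \ge\ 2^{2^{\Omega(\sqrt{\log n})}}.$$

### 5.2 The width is bounded

Fix any subset of the edges, and call these edges *present*. The *cost* of a vertex set is the least number of present edges and single vertices that cover it. Separations and tree decompositions below refer to all vertices and the present edges.

A *frame* for a list v_1,…,v_m is a complete binary subtree of a tree decomposition. Its bags must have cost at most 14, and its j-th leaf bag must contain v_j.

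**Lemma 8.** Each channel has a separation (L,R), with inputs in L and outputs in R, such that S=L∩R has cost at most 2. It also has a tree decomposition with bags of cost at most 38. This decomposition has a frame for the inputs and a frame for the outputs, and both root bags contain S.

*Proof.* For C_1, take L={u}, R={u,o}, and one bag. Now let m≥2.

**The separation.** Call a block *covered* if it is the guard of a present edge. Call a top-level tap *blocking* if, for some a, the block P^{1−a} is covered and so is P^a or Q^a.

In a nonblocking tap, a covered block Q^a meets no present edge from (II_a) or (III_a). Thus o_i and the covered Q-blocks are disconnected from all other vertices. Put them in R. If no tap is blocking, put everything else in L, so that S=∅.

Otherwise, consider the first blocking tap.

- If P⁰ and P¹ are both covered, take S=P⁰∪P¹. Put the edges of (I) on the left, and those of (II)–(IV) on the right.
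- Otherwise, P^{1−a} and Q^a are covered but P^a is not. Take S=P^{1−a}∪Q^a. Put (I) and (II_a) on the left, and (III_a) and (IV) on the right. No edge of (II_{1−a}) or (III_{1−a}) is present.

In both cases, put this tap's P-blocks in L, its Q-blocks and o_i in R, and S in both. Put all later vertices in R, and all remaining earlier vertices in L. This is the required separation.

**The decomposition.** By induction, each stage D_i has a separation (L_i,R_i) whose intersection S_i has cost at most 4. Join the decompositions of its two copies by a new bag S_i, adjacent to the roots of their input frames. This gives a decomposition of D_i with an input frame. Using the output frames instead gives one with an output frame.

For 1≤i≤m, construct a decomposition Π_i in three steps.

1. Restrict the output-framed decomposition of D_{i−1} to R_{i−1}. Restrict the input-framed decomposition of D_i to L_i.
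2. These two decompositions have disjoint vertex sets. Identify their frames node by node, taking unions of bags.
3. Add x_i, o_i and the covered blocks of tap i to every frame bag. Add p⁰_j, p¹_j, q⁰_j and q¹_j to leaf j.

Every present edge of the tap lies in a leaf bag. All bags have cost at most 14+14+6+4=38. The root contains S_{i−1}∪S_i∪{o_i}, and it contains S if tap i is the first blocking tap.

Next take a new complete binary tree with leaves 1,…,m. Give leaf i the bag

S ∪ S_{i−1} ∪ S_i ∪ {o_i}.

Give the internal node above leaves g+1,…,h the bag

S ∪ S_g ∪ S_{(g+h)/2} ∪ S_h.

These bags have cost at most 14, so they form an output frame. Attach the root of Π_i to leaf i.

To leaf 1, also attach the input-framed decomposition of D_0, restricted to L_0 and with S added to its root. Its root has cost at most 6, and it supplies the input frame. To leaf m, attach a decomposition of D_m restricted to R_m, at its root.

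Distinct attached pieces share only vertices from S and the sets S_i. In the new tree, the bags containing S_i are connected and include the leaves where the two sides of D_i are attached. The set S is in every new bag. So the result is a tree decomposition. ∎

Delete the vertices lying in no present edge. Every bag is now covered by 38 present edges, so each subset of the edges has generalized hypertree width at most 38. Hypertree width is at most three times generalized hypertree width plus one [AGG]. The β-hypertree width of H_m is therefore at most 115.

The bound survives adding singleton edges. It also survives adding edges {v,z} with a fresh vertex z, since each needs only a new leaf bag.

### 5.3 Hardness

Take a Max-Cut instance, padded to m vertices. On solutions with π=0, its objective is an integer linear function γ of the top-level variables p¹_j. For a polynomially large M, maximizing γ−Mπ over all solutions of the rules solves the instance.

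**Binary polynomial optimization and weighted MaxSAT.** Each rule is a conjunction of O(1) clauses whose variable sets are edges of H_m. Penalize violations with a larger polynomial weight. For MaxSAT, express the linear objective by unit clauses.

**#SAT.** Up to a constant, write γ−Mπ as a nonnegative integer combination of literals. Let ν be the number of variables. For each literal ℓ of weight t, add (ν+1)t clauses ℓ∨z to the clauses of the rules, each with a fresh z. A solution of value t′ now has 2^{(ν+1)t′} extensions. There are at most 2^ν solutions, so the model count determines the maximum value.

**Max-CSP.** Here each nonnegative reward function is given by its list of nonzero entries [CRŽ]. Express γ by unary rewards. Give reward M to each guarded rule whose premise and conclusion both hold. Give a much larger reward to each satisfied unguarded rule. Every list has constant length.

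Once the unguarded rules hold, a tap with blocks of size m′ earns at most (2m′+1)M. Indeed, with a=x_i, only (II_a), (III_a) and one of the two rules (IV) can earn a reward. Equality holds exactly when Q^a=P^a, y=x, Q^{1−a}=0 and o_i=a. So the optimal assignments are the solutions with π=0 that maximize γ.

All these reductions take time m^{O(log m)} and preserve the width bound. A quasi-polynomial algorithm for any of the four problems would give one for Max-Cut. ∎
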